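\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,algorithm}
\usepackage[noend]{algorithmic}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{problem}{Problem}
\newtheorem{example}{Application}

\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\eps{\epsilon}
\def\poly{\mathrm{poly}}
\def\HH{\mathcal{H}}
\def\GG{\mathcal{G}}
\def\one{\mathbf{1}}
\def\dist{\mathrm{dist}}
\def\Tr{\mathrm{Tr}}

\title{Structure at Every Scale:\\ Learning Subspace Juntas under All Factorizable Distributions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Vempala and Xiao asked for algorithms that learn a $0$-$1$ function of an unknown $k$-dimensional subspace of $\R^n$, given only that the components of the data inside and outside the subspace are independent. Their algorithm needs Gaussian noise, a moment condition and a robustness condition. For arbitrary noise, polynomial time was known for an intersection of two halfspaces with an inverse-polynomial margin. We solve the problem for every semialgebraic concept class and every factorizable distribution. For fixed $k,r,d$, any Boolean combination of $r$ polynomial inequalities of degree $d$ on the relevant subspace can be learned in time polynomial in $n$, $1/\eps$ and the number of bits of precision. In particular, this holds for the intersection of any constant number of halfspaces.

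Without a margin, the relevant subspace may have to be found to exponentially small error, far below the sampling error of any moment estimate. Our main tool shows that this is possible whenever it is necessary: data that crowds near an algebraic hypersurface can itself be used to double the precision. We combine this with a way of whitening an arbitrary distribution that preserves its unknown factorization.
\end{abstract}

\section{Introduction}

Independent Component Analysis (ICA) explains data as a linear image of independent scalar sources. Vempala and Xiao \cite{VX} studied a much weaker hypothesis. A distribution $F$ on $\R^n$ is \emph{factorizable}, written $F=F_VF_W$, if its projections to a subspace $V$ and to $W=V^\perp$ are independent. The two marginals are otherwise arbitrary. In supervised learning, $V$ holds the few features that determine the label and $W$ holds noise. Writing $\pi_V$ for orthogonal projection, a function $\ell=\ell\circ\pi_V$ with $\dim V\le k$ is a \emph{$k$-subspace junta}.

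\begin{problem}[Learning a $k$-subspace junta \cite{VX}]\label{prob}
Examples are drawn from $F=F_VF_W$ and labeled by a $k$-subspace junta $\ell$ on $V$. Both $F$ and $V$ are unknown. With probability at least $1-\delta$, output a hypothesis that disagrees with $\ell$ on at most an $\eps$ fraction of $F$.
\end{problem}

A single halfspace is learnable by linear programming, in time polynomial in the bit length of the input, however close the points are to the boundary. One would like the same guarantee in Problem~\ref{prob} for richer concepts. There are three obstacles.
\begin{enumerate}
\item The positive and negative examples can share any prescribed number of moments, even for two halfspaces \cite{DMRT}.
\item Both marginals can have heavy tails, so that a polynomial number of samples does not even determine the covariance matrix.
\item A constant fraction of the data can lie exponentially close to a place where several pieces of the boundary meet. An estimate of $V$ with error $1/\poly(n)$ does not classify these points, and they do not form a linearly separable set.
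\end{enumerate}
Earlier algorithms exclude the last two by assumption. In this paper we overcome all three.

\subsection{Related work}

The algorithm of \cite{VX} builds on the ICA algorithm of Frieze, Jerrum and Kannan \cite{FJK}. It runs in polynomial time if $F_W$ is Gaussian, every relevant direction is visible in a bounded number of moments (\emph{moment-learnability}), and small perturbations of $V$ change few labels (\emph{robustness}). The unsupervised problem with Gaussian noise is Non-Gaussian Component Analysis \cite{BKSSM,TV,GS}.

The closest result to ours is due to Diakonikolas, Ma, Ren and Tzamos \cite{DMRT}. They learn an intersection of two halfspaces with margin $\gamma$ under any factorizable distribution on the unit ball, with $\dim V=2$, in time $\poly(n,1/\gamma,1/\eps)$. To our knowledge, beyond that case the best bounds for halfspaces under general factorizable distributions were the distribution-free ones. For a constant number of halfspaces these are $n^{O(\log(1/\gamma))}$ with a margin \cite{KOS,KS}, and $2^{\sqrt n\,\mathrm{polylog}\,n}$ without one, by Alman, Patel and Servedio \cite{APS}. Much more is known for Gaussian, logconcave and related input distributions \cite{Vem,DIKZ,DKM,DIKM}. Those assumptions keep the data away from the boundary of the concept.

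We use several earlier ideas. The vector $La-b$ in Section~\ref{sec:structure} is the Stein vector that Blanchard et al.\ \cite{BKSSM} introduced for Gaussian noise. Its second-order accuracy for other noise is the mechanism behind the local convergence of FastICA \cite{Hyv}. Repeated rescaling with a determinant as potential follows Dunagan and Vempala \cite{DV1,DV2}. Gaussian damping of heavy tails was used for ICA by Anderson et al.\ \cite{AGNR}. Eigenvectors of randomly contracted tensors are used in \cite{GVX,DMRT}, and growing a subspace from moments conditioned on cells is the approach of \cite{DIKZ}.

\subsection{Results}

Let $\HH(k,r,d)$ be the class of functions
\[
\ell(x)=h\big(\one[q_1(\pi_Vx)\ge0],\dots,\one[q_r(\pi_Vx)\ge0]\big),
\]
where $\dim V\le k$, each $q_i$ is a real polynomial of degree at most $d$, and $h$ is any Boolean function. The integers $k,r,d$ are fixed throughout, and all constants may depend on them.

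We say that $(F,\ell)$ has \emph{resolution} $\gamma\in(0,1]$ if $F$ is supported in the unit ball and $\ell$ is constant on the ball of radius $\gamma$ around each point of the support. Only $\log(1/\gamma)$ enters our bounds. For $b$-bit inputs one can always take $\log(1/\gamma)=O(b+\log n)$ (Section~\ref{sec:applications}). Running times count operations on real numbers. These include square roots, exponentials, symmetric eigendecompositions, and drawing uniform or Gaussian numbers.

\begin{theorem}[Learning, arbitrary noise]\label{thm:main}
Let $F=F_VF_W$ be any factorizable distribution, and let $\ell\in\HH(k,r,d)$ be a junta on $V$ such that $(F,\ell)$ has resolution $\gamma$. Algorithm \textbf{Learn} solves Problem~\ref{prob} with time and sample complexity
\[
\poly\big(n,\ 1/\eps,\ \log(1/\gamma),\ \log(1/\delta)\big).
\]
Its hypothesis is a Boolean combination of $O(1)$ polynomial inequalities of degree at most $d$ in at most $k$ linear forms.
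\end{theorem}

The main step is an unsupervised theorem about refining an approximate factor. Let $N\ge n$ be a size parameter, larger than a sufficiently large constant. A random vector $X\in\R^n$ is \emph{regular} if:
\begin{enumerate}
\item[(R1)] $\E X=0$, $\E XX^T=I$, and $\pi_VX$ and $\pi_WX$ are independent;
\item[(R2)] $\E|X|^p=O_p(N^{3p})$ for every $p\ge1$;
\item[(R3)] $|\E\nabla G(X)|\le e^{N^2}$ for every smooth $G$ with $|G|\le1$ and bounded gradient.
\end{enumerate}
Condition (R3) only rules out structure below an exponentially small scale. We will reduce every instance to a regular one.

Let $L$ be an $n\times j$ matrix with $j\le k$. Its \emph{leak} is the operator norm $\|\pi_WL\|$. We call $L$ \emph{$\tau$-faithful} if, for every polynomial $q$ of degree at most $d$ on $\R^j$,
\[
\Pr\Big(\one[q(L^TX)\ge0]\ne\one[q(L^T\pi_VX)\ge0]\Big)\le\tau .
\]
For a faithful matrix, the noise has almost no effect on any polynomial inequality, whatever the size of its coefficients.

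\begin{theorem}[Refinement]\label{thm:refine}
Let $X$ be regular and $\tau\le1/N$. Let $L_0$ be an $n\times j$ matrix with singular values in $[1/2,2]$ and leak at most $\tau^{24}$. Given $L_0$ and samples of $X$, Algorithm \textbf{Refine} runs in time $\poly(1/\tau)$. With probability at least $1-\tau$ it returns a $\tau$-faithful $n\times j$ matrix of rank $j$ such that $|\pi_Ww|\le\tau$ for every unit vector $w$ in its column space.
\end{theorem}

Next we turn to moments. For a random vector $v$, let $T_a(v)$ be its $a$-th cumulant tensor minus that of a standard Gaussian of the same dimension. Thus $T_1$ is the mean and $T_2$ is the covariance minus the identity. Put $\|T\|=\max_{|w|=1}|T(w,\dots,w)|$. Let $\GG_j$ be the family of Boolean combinations of $K$ inequalities $q\ge0$ of degree at most $d$ on $\R^j$, where $K$ is the constant in the next lemma.

\begin{lemma}[Moment distance on cells]\label{lem:cells}
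There are constants $K,m,\eta_0>0$ with the following property. Let $\ell(u,v)$ be a Boolean combination of $r$ polynomial inequalities of degree at most $d$ in $(u,v)\in\R^j\times\R^{j'}$, where $j+j'\le k$. Then there are $K$ inequalities of degree at most $d$ in $u$ whose truth values partition $\R^j$ into cells $\Omega$ such that the following holds for every distribution of $(u,v)$ with finite moments.

If both labels have positive probability on $\{u\in\Omega\}$, then $j'\ge1$, and there are a label $y$ and an order $a\le m$ such that $\|T_a(v)\|\ge\eta_0$ conditionally on $\{u\in\Omega,\ \ell=y\}$.
\end{lemma}

So a form of moment-learnability holds automatically for these classes. It was conjectured in \cite{VX} that bounded VC dimension is enough for moment-learnability. Read literally, that is false (Proposition~\ref{prop:vc}).

We have not optimized the exponent in Theorem~\ref{thm:main}, and our bound on it grows quickly with $k,r,d$. Statistical query lower bounds \cite{DKS} indicate that some growth is needed. We do not resolve the problem of learning two halfspaces under distributions that are not factorizable.

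\subsection{Techniques}

We build a matrix $L$ one column at a time. Its columns lie almost in $V$, and they may be exponentially long. Suppose that we add a standard Gaussian $z$ to the coordinates $L^TX$. We then ask whether $z$ is correlated with the event that $L^TX+z$ lies in a tube around some algebraic hypersurface.

If there is no such correlation, the probability of every tube changes slowly under translation. A randomly translated tube misses most points, so every tube has small probability. Then a small leak cannot move many points across any hypersurface, and $L$ is faithful.

If there is a correlation, its direction is one in which the data has fine structure, and we double $L$ in that direction. This would also double the leak. But by independence, the correlation of $X$ with the same event equals that part of the leak up to a second-order term, so we can subtract it. The leak therefore grows additively while the volume of $L$ grows geometrically. Polynomially many steps reach any scale permitted by the resolution.

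Once $L$ is faithful, we can condition on semialgebraic events in the known coordinates while almost preserving independence. Either those coordinates predict the label, or Lemma~\ref{lem:cells} gives an event on which an unknown relevant direction has a non-Gaussian cumulant. That cumulant supplies the next column.

All of this needs isotropic position. Deleting outliers would couple $V$ with $W$, so we instead multiply $F$ by a sequence of mild Gaussian weights. We show that the resulting coupling also accumulates only additively.

\section{Structure of Stein vectors}\label{sec:structure}

We use two standard facts.

\paragraph{Semialgebraic families.} Let $\mathcal S$ be a family of subsets of $\R^j$ defined by a fixed first-order formula over the reals with $O(1)$ parameters. Then $\mathcal S$ has VC dimension $O(1)$, and the subsets that it cuts from $s$ given points can be listed in $s^{O(1)}$ operations \cite{BPR}. For the family $\GG_j$, linear programming in fixed dimension also gives a member that cuts out each subset. If $\E\varphi^2\le1$, then the empirical means of $\varphi\one_S$ over $s$ samples have expected error $O(s^{-1/2})$, uniformly over $S\in\mathcal S$ \cite[Theorem 2.14.1]{VW}.

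\paragraph{Volumes of tubes.} Fix $R=1+\sqrt{2k}$. For a nonzero polynomial $q$ of degree at most $d$ on $\R^j$ with zero set $Z(q)$, its \emph{tube} is
\[
S_q=\{y:\dist(y,Z(q))\le R\}.
\]
Tubes form a semialgebraic family that is closed under translation. By Wongkew's theorem \cite{Won}, a tube occupies an $O(1/H)$ fraction of any ball of radius $H\ge1$.

\medskip
Let $X$ be regular and let $z$ be an independent standard Gaussian in $\R^j$. For a matrix $L$ and a Borel set $S\subseteq\R^j$, define
\[
a(S)=\E\big[z\,\one_S(L^TX+z)\big]\in\R^j,\qquad
b(S)=\E\big[X\,\one_S(L^TX+z)\big]\in\R^n .
\]

\begin{lemma}[Cancellation]\label{lem:cancel}
If $L$ has leak at most $\beta$, then for every $S$,
\[
|b(S)|\le1,\qquad |La(S)|\le e^{N^2},\qquad
\big|\pi_W\big(La(S)-b(S)\big)\big|=O(\beta^2N^9).
\]
\end{lemma}

\begin{proof}
Let $G(y)=\E\one_S(y+z)$. Then
\[
\nabla G(y)=\E[z\one_S(y+z)],\qquad \nabla^2G(y)=\E[(zz^T-I)\one_S(y+z)],
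\]
so $|\nabla G|\le1$ and $\|\nabla^2G\|\le2$. With $Y=L^TX$ we have $a=\E\nabla G(Y)$ and $b=\E[XG(Y)]$. The first bound follows from isotropy and Cauchy--Schwarz. The second is (R3) for the function $x\mapsto G(L^Tx)$.

For the third, write $Y=Y_0+Y_1$ with $Y_0=L^T\pi_VX$ and $Y_1=L^T\pi_WX$. Then $|Y_1|\le\beta|X|$, and $Y_0$ is independent of $\pi_WX$. By Taylor's theorem,
\begin{align*}
\pi_Wb&=\E[\pi_WX]\,\E G(Y_0)+\E[\pi_WX\,Y_1^T]\,\E\nabla G(Y_0)+O(\beta^2\E|X|^3)\\
&=\pi_WL\,\E\nabla G(Y_0)+O(\beta^2N^9).
\end{align*}
Finally, $|a-\E\nabla G(Y_0)|\le2\beta\,\E|X|$ and $\|\pi_WL\|\le\beta$.
\end{proof}

\begin{lemma}[Tubes]\label{lem:tubes}
Suppose that $L$ has leak at most $\beta$, and that $|a(S)|\le2\eta$ for every tube $S$, where $\eta\le1$. Then $L$ is $O(\sqrt\eta+\beta^2)$-faithful.
\end{lemma}

\begin{proof}
Fix $q\ne0$, and let $Y,Y_0,Y_1$ be as above. Put $\psi(v)=\Pr(Y+z+v\in S_q)$. Then $\nabla\psi(v)=a(S_q-v)$, so $\psi$ is $2\eta$-Lipschitz. Average over $v$ in the ball of radius $H=\eta^{-1/2}$ about the origin. By the volume bound the average of $\psi$ is $O(1/H)$, and hence
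\[
\psi(0)\le O(1/H)+2\eta H=O(\sqrt\eta).
\]
Since $|z|\le R-1$ with probability at least $1/2$,
\[
\Pr\big(\dist(Y,Z(q))\le1\big)\le2\psi(0).
\]
If the inequality $q\ge0$ holds at exactly one of $Y$ and $Y_0$, then $q$ vanishes somewhere between them. So either $\dist(Y,Z(q))\le1$ or $|Y_1|>1$. The latter has probability at most $\E|Y_1|^2\le k\beta^2$.
\end{proof}

\section{Finding a basis}

In this section the algorithms receive samples of a regular vector $X$. Section~\ref{sec:general} removes this assumption.

\subsection{Refining the known directions}

\begin{algorithm}[h]
\caption{Refine}
\begin{algorithmic}[1]
\REQUIRE Matrix $L_0$, accuracy $\tau$.
\STATE $L\leftarrow\tau^{-7}L_0$.
\FOR{at most $\tau^{-3}$ iterations}
\STATE From fresh samples, compute estimates $\hat a(S),\hat b(S)$ with error at most $\tau^{23}$ for all tubes $S$.
\IF{$|\hat a(S)|<\tau^3$ for all tubes $S$}
\RETURN $L$.
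\ENDIF
\STATE Choose $S$ with $|\hat a(S)|\ge\tau^3$, and set $L\leftarrow L+(L\hat a-\hat b)\,\hat a^T/|\hat a|^2$.
\ENDFOR
\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:refine}]
By uniform convergence, $\poly(1/\tau)$ samples make all the estimates accurate with probability at least $1-\tau$. The estimates depend only on the subset that $S$ cuts from the sample, and these subsets can be listed in polynomial time. Assume that all estimates are accurate.

\emph{Leak.} We show by induction that the leak stays below $\beta=\tau^{16}$. Initially it is at most $\tau^{17}$. By Lemma~\ref{lem:cancel} and $N\le1/\tau$, one update increases it by at most
\[
\frac{|\pi_W(L\hat a-\hat b)|}{|\hat a|}
\le\frac{O(\beta^2N^9)+(\beta+1)\tau^{23}}{\tau^3}=O(\tau^{20}).
\]
The total over $\tau^{-3}$ updates is $O(\tau^{17})$, so the leak remains below $\beta$.

\emph{Volume.} With $e=\hat a/|\hat a|$, the updated matrix is
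\[
\Big(L-\frac{\hat b\,e^T}{2|\hat a|}\Big)(I+ee^T).
\]
The subtracted term has norm at most $\tau^{-3}$, since $|\hat b|\le2$. The last factor has determinant $2$ and does not decrease the least singular value. Hence the least singular value always exceeds
\[
\tau^{-7}/2-\tau^{-6}\ge\tau^{-7}/4.
\]
The subtraction therefore changes each singular value by a factor $1\pm4\tau^4$. So every update multiplies the product of the singular values by at least $3/2$.

\emph{Termination.} By Lemma~\ref{lem:cancel}, $|L\hat a|\le e^{N^2}+\tau^{23}\|L\|$. One update thus raises $\|L\|$ to at most
\[
(1+\tau^{20})\|L\|+\tau^{-3}(e^{N^2}+2).
\]
It follows that $\|L\|\le\tau^{-8}e^{N^2}$ throughout. Comparing with the growth in volume, there are $O(N^2+\log(1/\tau))$ updates. This is fewer than $\tau^{-3}$, so the algorithm returns a matrix.

At that point $|a(S)|\le2\tau^3$ for every tube. By Lemma~\ref{lem:tubes}, $L$ is $O(\tau^{3/2})$-faithful, and hence $\tau$-faithful. A unit vector $w$ in its column space has $|\pi_Ww|\le\beta/(\tau^{-7}/4)\le\tau$.
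\end{proof}

\subsection{Extending the basis}

Now let $X$ carry a label $\ell\in\HH(k,r,d)$ that is a junta on $V$, and assume $\eps\ge1/N$. We allow $j=0$, in which case $L$ is empty and trivially faithful.

\begin{algorithm}[h]
\caption{Extend}
\begin{algorithmic}[1]
\REQUIRE An $n\times j$ matrix $L$, accuracy $\tau$.
\STATE Let $\hat\Pi$ be the projection orthogonal to the columns of $L$.
\STATE Draw $\poly(1/\tau)$ labeled samples and $N$ standard Gaussian vectors $g\in\R^n$.
\FOR{each nonempty subset of the sample of the form $\{L^TX\in\Omega,\ \ell=y\}$ with $\Omega\in\GG_j$}
\STATE On this subset, compute the empirical tensors $\hat T_1,\dots,\hat T_m$ of $\hat\Pi X$, viewed as a random vector in the range of $\hat\Pi$.
\STATE List $\hat T_1/|\hat T_1|$ if $\hat T_1\ne0$.
\STATE For each $2\le a\le m$ and each $g$, list an orthonormal eigenbasis of $\hat T_a(\cdot,\cdot,g,\dots,g)$.
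\ENDFOR
\RETURN the list.
\end{algorithmic}
\end{algorithm}

For a listed vector $w$, let $L[w]$ be the matrix whose columns are an orthonormal basis of the column space of $L$, followed by $w$.

\begin{lemma}[Basis extension]\label{lem:extend}
There is a constant $C_1\ge1$ such that the following holds for $\tau\le N^{-C_1}$. If $L$ satisfies the conclusion of Theorem~\ref{thm:refine}, then at least one of these statements is true.
\begin{enumerate}
\item For some $\Omega\in\GG_j$, the function $\one_\Omega(L^TX)$ predicts the label with error at most $2\eps$.
\item We have $j<\dim V$, and with probability at least $1-1/N$, \textbf{Extend} lists a vector $w$ such that $L[w]$ has singular values in $[1/2,2]$ and leak at most $\tau^{1/3}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $U$ be the column space of $\pi_VL$, which has dimension $j$. Let $V'$ be its orthogonal complement in $V$, and let $\Pi$ be the projection onto $U^\perp=V'\oplus W$. Then $\|\hat\Pi-\Pi\|=O(\tau)$. Put $u=L^T\pi_VX$ and $v=\pi_{V'}X$. The vector $\pi_VX$ is a linear function of $(u,v)$, so Lemma~\ref{lem:cells} applies.

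Suppose that on each of its at most $2^K$ cells, one of the labels has probability at most $2^{-K}\eps$. Then a union of cells predicts the label from $u$ with error at most $\eps$. By faithfulness, replacing $u$ with $L^TX$ adds at most $K\tau\le\eps$ to the error. This is the first statement.

Otherwise $V'\ne0$, and there is an event $A=\{u\in\Omega,\ \ell=y\}$ of probability at least $2^{-K}\eps$ on which $\|T_a(v)\|\ge\eta_0$ for some $a\le m$. The event $A$ is determined by $\pi_VX$. Conditionally on it, $v$ and $\pi_WX$ are still independent, and $\pi_WX$ is still isotropic. Cumulants of independent vectors add, so the conditional tensors of $\Pi X$ satisfy
\[
T_a=T_a(v)+T_a(\pi_WX),\qquad T_1(\pi_WX)=0,\qquad T_2(\pi_WX)=0 .
\]

The algorithm tries the event $\hat A=\{L^TX\in\Omega,\ \ell=y\}$, which differs from $A$ with probability at most $K\tau$. By Cauchy--Schwarz and (R2), the conditional moments of order at most $m$ on $A$ and on $\hat A$ differ by $N^{O(1)}\sqrt\tau$. The event $\hat A$ is fixed before the sample is drawn, so Chebyshev's inequality controls the empirical moments on it. Cumulants are polynomials in the moments. Thus, with probability at least $1-1/N^2$, the tensor $\hat T_a$ is within $N^{O(1)}\sqrt\tau$ of $T_a$ in Frobenius norm.

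We claim that some listed $w$ satisfies
\begin{equation}\label{eq:close}
\dist(w,V')\le N^{O(1)}\sqrt\tau .
\end{equation}
If $a=1$ this is immediate, because $T_1\in V'$ and $|T_1|\ge\eta_0$.

For $a\ge2$, the matrix $M=T_a(\cdot,\cdot,g,\dots,g)$ vanishes on $U$. It has a block $M'$ on $V'$ that depends only on $\pi_{V'}g$, and a block $M''$ on $W$ that depends only on $\pi_Wg$. Let $\lambda$ be an eigenvalue of $M'$ of largest absolute value. We show that with probability $\Omega(1)$, its distance from $0$ and from the spectrum of $M''$ is $\Omega(1/n)$.

For $a=2$ this holds because $M''=0$ and $|\lambda|\ge\eta_0$. For $a\ge3$, write $\pi_{V'}g=t\omega$, where $t>0$ and $\omega$ is a uniform unit vector in $V'$. Then $\lambda=t^{a-2}\lambda(\omega)$, and
\[
|\lambda(\omega)|\ge|T_a(v)(\omega,\dots,\omega)|.
\]
Forms of degree $a$ and norm one in at most $k$ variables form a compact set. So for a constant $c>0$, we have $|\lambda(\omega)|\ge c$ with probability at least $1/2$. Fix such an $\omega$, and fix $\pi_Wg$. On $[1,2]$ the map $t\mapsto t^{a-2}\lambda(\omega)$ is monotone, with slope at least $c$ in absolute value. At most half of this interval is therefore mapped within $c/(4n)$ of an eigenvalue of $M''$. The density of $t$ is $\Omega(1)$ on $[1,2]$, which proves the assertion.

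With probability $1-e^{-\Omega(N)}$, one of the $N$ vectors $g$ gives this gap and has $|g|\le N$. The corresponding empirical matrix is within $N^{O(1)}\sqrt\tau$ of $M$. By Weyl's inequality, one of its listed eigenvectors $w$ has $|(M-\lambda I)w|\le N^{O(1)}\sqrt\tau$. On $U\oplus W$, the singular values of $M-\lambda I$ are $\Omega(1/n)$. This gives \eqref{eq:close}.

The exponents above do not depend on $C_1$. For $C_1$ large, the bound in \eqref{eq:close} is at most $\tau^{1/3}/2$. The column space of $L$ is within $O(\tau)$ of $U$, which is orthogonal to $V'$. The second statement follows.
\end{proof}

\section{General noise model}\label{sec:general}

We return to an arbitrary $F=F_VF_W$ of resolution $\gamma$. Let $N$ be the larger of $\lceil n\log_2(2/\gamma)/\eps\rceil$ and a sufficiently large constant, and put $\nu=\gamma/N$. Add an independent $\mathcal N(0,\nu^2I)$ vector to every example, and call the resulting distribution $\bar F$. It is factorizable over the same subspaces.

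The perturbation changes the value of $\ell$ with probability at most $e^{-N}$, since only its component in $V$ matters. We use $\poly(N)$ examples, so we may assume that all of them are labeled by $\ell$. The density $f$ of $\bar F$ satisfies
\begin{equation}\label{eq:smooth}
f\le(2\pi\nu^2)^{-n/2},\qquad
\int|\partial_ef|\le1/\nu\ \text{ for unit vectors }e,\qquad
\E_{\bar F}|x|^2\le2 .
\end{equation}

\subsection{Whitening}

\begin{algorithm}[h]
\caption{Whiten}
\begin{algorithmic}[1]
\REQUIRE Accuracy $\zeta\in(0,1)$.
\STATE $\lambda\leftarrow N^{-6}$, \ $\xi\leftarrow\zeta\lambda^4$, \ $Q_0(x)\leftarrow\lambda|x|^2$, \ $A_0\leftarrow\lambda I$.
\FOR{$t=0,1,\dots,N^2$}
\STATE Sample from $F_t\propto e^{-Q_t}\bar F$ by rejection.
\STATE Compute the empirical mean $\hat\mu$ and covariance $\hat\Gamma$, to error $\xi$ in the coordinates $A_t^{1/2}x$.
\IF{$\hat\Gamma\succeq\lambda A_t^{-1}$}
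\RETURN the sampler for $F_t$ and the map $x\mapsto X'=\hat\Gamma^{-1/2}(x-\hat\mu)$.
\ENDIF
\STATE $B\leftarrow\lambda(\hat\Gamma+\lambda A_t^{-1})^{-1}$.
\STATE $A_{t+1}\leftarrow A_t+B$, \ $Q_{t+1}(x)\leftarrow Q_t(x)+(x-\hat\mu)^TB(x-\hat\mu)$.
\ENDFOR
\end{algorithmic}
\end{algorithm}

\begin{lemma}[Whitening]\label{lem:whiten}
\textbf{Whiten} runs in time $\poly(N/\zeta)$. With probability at least $0.99$ it returns a sampler and a map for which there is a distribution $P=P_VP_W$ with these properties.
\begin{enumerate}
\item In total variation, $P$ is within $\eps$ of $\bar F$ and within $\zeta$ of the sampler's output.
\item Under $P$ we have $X'=\Sigma^{1/2}X+\mu$ with $\|\Sigma-I\|\le\zeta$ and $|\mu|\le\zeta$. Here $X$ is regular with respect to a rotation of the pair $(V,W)$, and the label, as a function of $X$, is a member of $\HH(k,r,d)$ on the rotated $V$.
\end{enumerate}
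\end{lemma}

\begin{proof}
Let $Z_t=\E_{\bar F}e^{-Q_t}$. Since $Q_t\ge0$, we can write
\[
Q_t(x)=(x-c_t)^TA_t(x-c_t)+\min Q_t,\qquad \min Q_t\ge0 .
\]
While $Z_t\ge1/2$, rejection sampling is efficient, and $|A_t^{1/2}(x-c_t)|$ has moments $O_p(1)$ under $F_t$. So $\poly(N/\zeta)$ samples make all the estimates accurate with the required probability. Assume that they are.

\emph{Mass and termination.} We have $0\preceq B\preceq A_t$ and $\Tr(B\hat\Gamma)\le n\lambda$. Therefore
\[
Z_{t+1}/Z_t\ge1-\E_{F_t}\big[(x-\hat\mu)^TB(x-\hat\mu)\big]\ge1-2n\lambda .
\]
Also $Z_0\ge1-2\lambda$. For $t\le N^2$ this gives $Z_t\ge1-3N^{-3}$. Hence $F_t$ is within $3N^{-3}$ of $\bar F$ in total variation. The relative entropy of $F_t$ with respect to $\bar F$ is nonnegative, so
\begin{equation}\label{eq:energy}
\E_{F_t}Q_t\le\log(1/Z_t)=O(N^{-3}).
\end{equation}
If the stopping test fails, then $A_t^{-1/2}BA_t^{-1/2}$ has an eigenvalue above $1/2$, so $\det A_{t+1}\ge\frac32\det A_t$. On the other hand, \eqref{eq:smooth} gives $Z_t\le(2\nu^2)^{-n/2}(\det A_t)^{-1/2}$. The algorithm thus stops after $O(n\log(N/\gamma))=O(N\log N)$ steps, which is fewer than $N^2$.

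\emph{Independence.} Let $J=\pi_V-\pi_W$, and let $\alpha_t$ be the least $\alpha\ge0$ with
\[
e^{-\alpha}A_t\preceq JA_tJ\preceq e^{\alpha}A_t .
\]
Then $\alpha_0=0$. We will show that, as long as $\alpha_t\le\lambda^2$,
\begin{equation}\label{eq:alpha}
\alpha_{t+1}\le\big(1+O(N^{-3})\big)\alpha_t+O(\xi/\lambda).
\end{equation}
By induction, it follows that $\alpha_t=O(N^2\xi/\lambda)\le\zeta\lambda^2$ throughout.

Fix $t$ and write $\alpha=\alpha_t$. The matrix $D=(A_t+JA_tJ)/2$ is block diagonal. Pass to the coordinates $D^{1/2}(x-c_t)$, in which $\bar F$ is still factorizable. In these coordinates $A_t=I+E$, where $E$ has zero diagonal blocks and $\|E\|\le\alpha$. Define the factorizable distribution
\[
P\propto e^{-|x|^2}\bar F .
\]
Since $Q_t\ge(1-\alpha)|x|^2$, Jensen's inequality shows that its normalizing constant is at least $Z_t^{1/(1-\alpha)}\ge1/4$. Thus $P\le4e^{-|x|^2}\bar F$, and $\E_P[|x|^pe^{|x|^2/2}]=O_p(1)$. Now $F_t\propto e^{-x^TEx}P$. Expanding the exponential, every $\varphi$ with $|\varphi|=O(1+|x|^2)$ satisfies
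\begin{equation}\label{eq:expand}
\E_{F_t}\varphi=\E_P\varphi-\mathrm{Cov}_P(\varphi,x^TEx)+O(\alpha^2)=\E_P\varphi+O(\alpha).
\end{equation}
In particular, $\E_P|x|^2=O(N^{-3})$ by \eqref{eq:energy}.

Let $\Gamma$ be the covariance of $F_t$, and let $M=\Gamma+\lambda A_t^{-1}\succeq\lambda I/2$. For unit vectors $u\in V$ and $v\in W$, let $\sigma(u),\sigma(v)$ be the standard deviations of $u^Tx,v^Tx$ under $P$. Apply \eqref{eq:expand} to these two linear forms, centered under $P$, and to their product. We have $|x^TEx|\le2\alpha|\pi_Vx||\pi_Wx|$. Independence under $P$ and Cauchy--Schwarz then give
\[
|u^T\Gamma v|\le\alpha\,\sigma(u)\sigma(v)\,\E_P|x|^2+O(\alpha^2).
\]
Also $\sigma(u)^2=u^T\Gamma u+O(\alpha)\le2u^TMu$, and likewise for $v$. Since $\alpha\le\lambda^2$, we obtain
\[
|u^T\Gamma v|\le\kappa\sqrt{(u^TMu)(v^TMv)},\qquad \kappa=O(\alpha N^{-3}).
\]
This implies $J\Gamma J-\Gamma\preceq\kappa(M+JMJ)$. Together with $JA_t^{-1}J\preceq e^\alpha A_t^{-1}$, it gives
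\[
JMJ\preceq e^\alpha M+\kappa(M+JMJ),\qquad\text{so}\qquad JMJ\preceq e^{\alpha+3\kappa}M .
\]
Conjugating by $J$ gives the opposite inequality. The matrix $\hat\Gamma+\lambda A_t^{-1}$ lies between $(1-\xi/\lambda)M$ and $(1+\xi/\lambda)M$. So $B$ and $JBJ$ agree up to a factor $e^{\alpha+3\kappa+O(\xi/\lambda)}$. The same is true of $A_t$ and $JA_tJ$, and therefore of the sums. This proves \eqref{eq:alpha}.

\emph{Regularity.} Take $P$ at the last step. By \eqref{eq:expand}, it is within $O(\alpha)$ of $F_t$ in total variation, which proves the first property. In the coordinates above, its mean and covariance are within $O(\alpha+\xi)$ of $\hat\mu$ and $\hat\Gamma$, and $\hat\Gamma\succeq\lambda I/2$. Let $\mu$ and $\Sigma$ be the mean and covariance of $X'$ under $P$. Then $|\mu|$ and $\|\Sigma-I\|$ are $O((\alpha+\xi)/\lambda)\le\zeta$.

Put $X=\Sigma^{-1/2}(X'-\mu)$. The covariance of $P$ is block diagonal, so whitening by its symmetric square root preserves $V$ and $W$. Any other exact whitening differs from that one by an orthogonal map. This gives (R1) and the assertion about the label. The bound $|X|=O(\lambda^{-1/2})(1+|x|)$ gives (R2).

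For (R3), return to the original coordinates, where $\|D\|\le\|A_t\|\le2^{N^2}$. By \eqref{eq:smooth}, the density $p$ of $P$ satisfies
\[
\int|\partial_ep|\le4\big(1/\nu+\|D\|^{1/2}\big)
\]
for every unit vector $e$. Since $P\le4\bar F$, its covariance has norm at most $8$. Whitening thus multiplies this bound by at most $\sqrt8$, and the result is below $e^{N^2}$. Integration by parts gives (R3).
\end{proof}

\subsection{The learning algorithm}

Set $\tau_k=N^{-C_1}$ and $\tau_j=\tau_{j+1}^{72}$ for $0\le j<k$.

\begin{algorithm}[h]
\caption{Learn}
\begin{algorithmic}[1]
\STATE Run \textbf{Whiten}. In Lines 2--7, use the sampler and the coordinates that it returns.
\STATE Let $\mathcal L_0$ contain only the empty matrix.
\FOR{$j=0,\dots,k$ and each $L\in\mathcal L_j$}
\STATE Record the function $\one_\Omega(L^TX')$, with $\Omega\in\GG_j$, of least error on a fresh sample.
\IF{$j<k$}
\FOR{each $w$ listed by \textbf{Extend}$(L,\tau_j)$}
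\STATE Add \textbf{Refine}$(L[w],\tau_{j+1})$ to $\mathcal L_{j+1}$, if it returns a matrix of full rank.
\ENDFOR
\ENDIF
\ENDFOR
\STATE Compose each recorded function with $N$ independent shifts $x\mapsto x+\nu g$, where $g\sim\mathcal N(0,I)$.
\RETURN the resulting function of least error on a fresh sample from $F$.
\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Each call lists $\poly(N)$ vectors and the depth is $k$. So Lines 2--7 use $\poly(N)$ operations and samples, and this polynomial does not depend on $\zeta$. Choose $\zeta=1/\poly(N)$ so small that, with probability $0.99$, all of these samples can be coupled with samples from $P$.

We first account for the fact that the algorithm sees $X'$ in place of $X$. When it holds a matrix $L'$, the analysis uses $L=\Sigma^{1/2}L'$. Then $L'^TX'$ and $L^TX$ differ by a constant vector. Tubes and the sets in $\GG_j$ are closed under translation, so they cut the same subsets from the sample in either case. The update of $L'$ in \textbf{Refine} is exactly the update of $L$, with $\hat b$ changed by $O(\zeta)$. In \textbf{Extend}, the moments and the column space change by $N^{O(1)}\zeta$, and multiplying the listed vectors by $\Sigma^{1/2}$ changes them by $O(\zeta)$. For small enough $\zeta=1/\poly(N)$, these changes are absorbed in the estimation errors. Theorem~\ref{thm:refine} and Lemma~\ref{lem:extend} therefore apply.

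Call $L\in\mathcal L_j$ \emph{good} if it satisfies the conclusion of Theorem~\ref{thm:refine} with $\tau=\tau_j$. The empty matrix is good. Suppose that $L$ is good and that the second statement of Lemma~\ref{lem:extend} holds. Then with high probability some $L[w]$ has leak at most $\tau_j^{1/3}=\tau_{j+1}^{24}$, and \textbf{Refine} turns it into a good member of $\mathcal L_{j+1}$. This cannot continue past $j=\dim V$.

So, except with probability $O(1/N)$, we reach a good matrix for which the first statement holds. By uniform convergence, the function recorded there has error at most $3\eps$ under $P$. Its error under $\bar F$ is at most $4\eps$.

After a random shift, its expected error under $F$ is at most $4\eps+e^{-N}\le5\eps$. By Markov's inequality, one of the $N$ shifts has error at most $10\eps$ with high probability. The last line then returns a function of error at most $11\eps$. The overall success probability is at least $0.9$.

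To finish, replace $\eps$ by $\eps/12$, repeat $O(\log(1/\delta))$ times with a polynomial time limit on each run, and keep the best output on a fresh sample.
\end{proof}

\section{Moment distance}

\begin{proof}[Proof of Lemma~\ref{lem:cells}]
Regard each of the $r$ polynomials $q_i(u,v)$ as a polynomial in $v$. Its coefficient vector $c_i(u)$ has $O(1)$ entries, each a polynomial of degree at most $d$ in $u$. For an integer $s\ge1$, consider all inequalities
\[
\pm\big(c_{i,p}(u)-\theta\,c_{i,p'}(u)\big)\ge0,
\]
where $p,p'$ range over the entries of $c_i$, and $\theta$ ranges over the multiples of $1/s$ in $[-1,1]$.

Their truth values determine whether $c_i(u)=0$. If it is nonzero, they determine a largest entry in absolute value, its sign, and the ratio of every entry to it within $1/s$. So on each cell, either $q_i(u,\cdot)$ vanishes identically, or $q_i(u,\cdot)/\|c_i(u)\|_\infty$ is coefficientwise within $1/s$ of a fixed polynomial $f_i$ whose largest coefficient has absolute value $1$. If $j'=0$, the label is constant on each cell.

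We claim that for some $s$, the lemma holds with this partition, $m=s$ and $\eta_0=1/s$. If not, then for every $s$ there is a counterexample: a concept, a cell $\Omega_s$, and a distribution for which both conditional laws of $v$ have $\|T_a\|<1/s$ for all $a\le s$. Pass to a subsequence along which $j'$, the Boolean function and the set of vanishing polynomials are fixed, and each remaining $f_i$ converges to a nonzero polynomial.

Choose an open ball $\mathcal B\subset\R^{j'}$ whose closure avoids the zeros of these limits. For large $s$, each inequality $q_i(u,v)\ge0$ has a constant truth value on $\Omega_s\times\mathcal B$. So the label is constant there.

On the other hand, every moment of each conditional law converges to the corresponding Gaussian moment. By the method of moments, both laws converge weakly to the standard Gaussian. For large $s$ they both give positive probability to $\mathcal B$, so both labels occur on $\Omega_s\times\mathcal B$. This is a contradiction.
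\end{proof}

The constant $m$ depends on how the concept is described. It cannot be bounded in terms of the VC dimension of the class.

\begin{proposition}\label{prop:vc}
For every $m$ there are a distribution $F_V$ on $\R$ and a concept $\ell$ that takes each value with probability $1/2$, such that both $F_V$ and the distribution of positive examples have the first $m$ moments of a standard Gaussian. The class $\{\ell\}$ has VC dimension $0$.
\end{proposition}

\begin{proof}
The Gauss--Hermite quadrature rules with $m$ and $m+1$ nodes are probability measures that match at least $2m-1$ Gaussian moments. Their nodes interlace strictly. Let $F_V$ be their average, and let $\ell$ be the indicator of a small neighborhood of the nodes of the first rule.
\end{proof}

\section{Applications}\label{sec:applications}

We first check that finite precision implies finite resolution. Suppose that the coordinates of the examples, and the coefficients of the polynomials $x\mapsto q_i(\pi_Vx)$, are multiples of $2^{-b}$ of absolute value at most $2^b$. The values of these polynomials on the examples are then multiples of $2^{-b(d+1)}$. Adding $2^{-b(d+1)-1}$ to each polynomial changes no label, and it makes every value at least that large in absolute value. Within distance $1$ of the examples, the gradients are at most $(2^bn)^{O(1)}$. After scaling into the unit ball, we therefore have $\log(1/\gamma)=O(b+\log n)$.

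In the following examples, $F=F_VF_W$ is arbitrary and $\dim V$ is bounded by a constant. Theorem~\ref{thm:main} gives running time $\poly(n,b,1/\eps,\log(1/\delta))$ in each case.

\begin{example}[Functions of halfspaces]
Let $\ell$ be an intersection, or any Boolean function, of a constant number of halfspaces with normals in $V$. This is the case $d=1$. It extends the theorem of \cite{DMRT} from two halfspaces to any constant number, and it replaces the dependence on $1/\gamma$ with a dependence on $\log(1/\gamma)$.
\end{example}

\begin{example}[Curved boundaries]
Let $\ell$ be a Boolean combination of a constant number of ellipsoids or other polynomial inequalities of constant degree on $V$. The concept need not be convex, and the data may concentrate on its boundary, including the singular points.
\end{example}

\begin{example}[Small neural networks]
Let $\ell$ be the thresholded output of a ReLU network of any depth with a constant number $s$ of neurons, whose first-layer weights lie in $V$. For each activation pattern, the input to every neuron and the output of the network are affine functions. So $\ell\in\HH(k,(s+1)2^s,1)$.
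\end{example}

\end{document}
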